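\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\numberwithin{equation}{section}
\def\RR{\mathbb R}
\def\Lie{\mathcal L}
\def\Ric{\operatorname{Ric}}
\def\Scal{\operatorname{Scal}}
\def\dv{\operatorname{div}}
\def\tr{\operatorname{tr}}
\def\lla{\langle\!\langle}
\def\rra{\rangle\!\rangle}
\def\fin{\begin{flushright}{\it Q.E.D.}\end{flushright}}

\begin{document}

\title{Nonlinear Stability of the Witten Bubble of Nothing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Witten bubble of nothing is asymptotically stable as a
solution of the five-dimensional vacuum Einstein equations. No symmetry is
imposed, and the mass of the perturbation may have either sign. Initial data
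close to those of Witten in a weighted Sobolev space have a causally
geodesically complete development, which converges to the Witten metric
exponentially in the de Sitter time. The proof relies on a mass gap for the
gravitational Kaluza-Klein modes and on a non-local wave gauge that follows
the bubble. In particular, the Brill-Horowitz bubbles of small negative mass
form no singularity and settle down to the Witten bubble.
\end{abstract}

\maketitle

\section{Introduction}

The bubble of nothing was discovered by E.~Witten in 1982 \cite{witten}. It is
a vacuum space-time which resembles the Kaluza-Klein universe
$\RR^{1+3}\times S^1$ at large distance, and in which the circle closes off
smoothly along a uniformly accelerated sphere. Witten proposed it as the state
into which the Kaluza-Klein vacuum decays by tunnelling. This scenario
presupposes that the expanding bubble is classically stable, and physicists
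have examined the question from several sides. Brill and Horowitz \cite{bh}
constructed bubble initial data of negative mass, and Corley and Jacobson
\cite{cj} showed that such bubbles begin by expanding. A first numerical
evolution suggested that a naked singularity forms \cite{ss}, while the later
simulations of Sarbach and Lehner \cite{sl} found none. Aharony, Fabinger,
Horowitz and Silverstein \cite{afhs} excluded growing modes for scalar fields.
They also argued against growing $U(1)$-invariant gravitational modes on the
four-dimensional analogue of the bubble, and left the general case open.\\

The mathematical study of this space-time began with Bachelot \cite{bachelot}.
He proved its global hyperbolicity, developed the spectral and scattering
theory of the Klein-Gordon equation on it, and listed its nonlinear stability
among the open problems. Since then, Huneau, Stingo and Wyatt \cite{hsw} have
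established the classical stability of $\RR^{1+3}\times S^1$. Recently Gautam
\cite{gautam} obtained small data global existence for semilinear wave
equations with a null condition on the fixed Witten background, as a model for
the stability problem. We know of no previous stability theorem for the
Einstein equations themselves near the bubble, even for the linearized
equations or under a symmetry assumption. In this paper we prove the nonlinear
stability without symmetry.\\

Let us describe the result. We normalize the radius of the circle at infinity
to $1$. With polar coordinates $(x,\psi)$ on $\RR^2$ and $\rho=\cosh x$, the
Witten metric on $\RR_t\times\Sigma$, $\Sigma=S^2\times\RR^2$, is
$$
g_0=\rho^2\left(-dt^2+\cosh^2t\,d\Omega^2+dx^2\right)+\tanh^2x\,d\psi^2 .
$$
The bubble is the de Sitter space $\{x=0\}$. Fix $0<\gamma<\alpha<1$. We
consider vacuum data on $\Sigma$ that are close to those of $g_0$ at $t=0$, in
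a Sobolev space of high order whose weight corresponds to the decay
$\rho^{-\alpha}$ of the metric. Since $\alpha<1$, a mass term is allowed.
Theorem \ref{main} states that the maximal globally hyperbolic development of
such data is causally geodesically complete, and that its future half is
$([0,\infty)\times\Sigma,g)$ with
$$
|g-g_0|\leq C\varepsilon\,e^{-\gamma t}\rho^{-\alpha}.
$$
Here $\varepsilon$ is the size of the data, and the components are taken in an
orthonormal frame of $g_0$ adapted to the above splitting. Derivatives obey the
same estimate. There is no parameter to modulate: the limit is $g_0$ itself.\\

The paper is organized as follows. In section 2 we write $g_0$ as a conformal
multiple of the product of $dS^3$ with a cusped surface $N$. In the
corresponding frame the Einstein equations have bounded coefficients. Any
exponential decay in $t$ then makes the quadratic terms integrable, so no null
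condition is needed. Moreover the derivatives along $S^2$ come with a factor
$e^{-t}$, and the late time dynamics is that of a stationary model on
$\RR_t\times N$.

The choice of gauge is delicate, because a displacement of the bubble grows like
$e^t$ in this frame. In section 3 we add to the wave gauge a non-local term,
which recovers a vector field from its Lie derivative and gives it a positive
mass. We also show that the energies of all orders grow at most like $e^{C_*t}$,
with $C_*$ independent of the order.

Section 4 contains the spectral analysis of the linearized equations on the
model. The main point is that the scalar gravitational modes which depend on
$\psi$ have squared de Sitter mass at least $1$. In section 5 we treat the modes
independent of $\psi$ by means of a master equation, and we prove that all the
components of the linearized metric decay in our gauge, with a loss of
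derivatives. In section 6 this loss is absorbed by interpolation, and the main
theorem follows. Section 7 shows that the admissible data are plentiful and
include the Brill-Horowitz bubbles of small mass.\\

Several ideas come from earlier work. Gauge source terms that damp the metric
go back to Ringstr\"om \cite{ringstrom} and Hintz and Vasy \cite{hv18}. The
combination of growing high order energies with decay for a late time model
operator is used by Hintz and Vasy in \cite{hv24}, and a related interpolation
argument appears in Fang \cite{fang}. The gauge of section 4 is a counterpart of
the Regge-Wheeler gauge for higher dimensional black holes, for which see Kodama
and Ishibashi \cite{ki}. The elimination of the warp factor through its
constraint is inspired by Douglas \cite{douglas}. Master equations for scalar
perturbations of vacuum bubbles appear in \cite{gmst}. The operator $L$ below
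and the conformal coordinate on $N$ are taken from \cite{bachelot}. Apart from
standard elliptic and hyperbolic theory, the proofs are self-contained.

\section{The Witten space-time}

We use the signature $(-,+,+,+,+)$. On $N=\RR^2$ we put
\begin{equation}\label{not}
\begin{gathered}
\rho=\cosh x,\quad w=\ln\rho,\quad s=\tanh x,\quad b=\frac s\rho\leq\frac12,
\quad \nu=\frac{s'}{s}=\frac1{\sinh x\cosh x},\\
n=dx^2+b^2d\psi^2,\qquad c=\rho^2n=\rho^2dx^2+s^2d\psi^2 .
\end{gathered}
\end{equation}
A prime stands for $\partial_x$. The metrics $n$ and $c$ are smooth and complete,
with Gauss curvatures $K_n=6\rho^{-2}-1$ and $K_c=3\rho^{-4}$. We write $dn,dc$
for their area forms, and $\nabla,\Delta$ for the connection and the connection
Laplacian of $n$. Then
$$
g_0=\rho^2\tilde g,\qquad \tilde g=-dt^2+\cosh^2t\,d\Omega^2+n .
$$
The data of $g_0$ at $t=0$ are $\bar g_0=\rho^2(d\Omega^2+n)$ and $\bar k_0=0$.

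Let $e_0=\partial_t$, and let $e_I$, $I=1,2$, be an orthonormal basis of $TS^2$
divided by $\cosh t$. Using these vectors, we regard tensors on
$\RR\times\Sigma$ as time-dependent tensors over the Euclidean bundle
$\RR\oplus TS^2\oplus TN$ on $\Sigma=S^2\times N$. We denote the Euclidean norm
by $|\cdot|$ and set
$$
D=(\nabla^S,\nabla),\qquad
\partial=\left(\partial_t,\frac1{\cosh t}\nabla^S,\nabla\right),
$$
where $\nabla^S$ is the connection of the unit sphere. The connection
$\tilde\nabla$ of $\tilde g$ acts as $\partial_t$ along $e_0$, as $\nabla$ along
$N$, and
\begin{equation}\label{conn}
\tilde\nabla_{e_I}=\frac1{\cosh t}\nabla^S_I+(\tanh t)B_I,\qquad
B_Ie_0=e_I,\quad B_Ie_J=\delta_{IJ}e_0 .
\end{equation}
A \emph{bounded coefficient} is a field that is bounded together with all its
derivatives in $\partial_t$ and $D$. The curvature of $\tilde g$ and the form
$dw$ are examples.

The \emph{model} is the same space-time with the flat slicing of $dS^3$:
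$$
g_\infty=\rho^2\tilde g_\infty,\qquad
\tilde g_\infty=-dt^2+e^{2t}|dy|^2+n,\qquad y\in\RR^2,\quad
e_I=e^{-t}\partial_{y^I}.
$$
It is Ricci flat. On the model we only consider tensors independent of $y$, and
(\ref{conn}) becomes $\tilde\nabla_{e_I}=B_I$. A tensor on $\RR\times\Sigma$
defines such a tensor for each $\omega\in S^2$. From (\ref{conn}) we get the
following fact.
\begin{enumerate}
\item[$(*)$] For $t\geq0$, a linear operator built from $\tilde\nabla$,
$\tilde g$, the curvature of $\tilde g$ and $dw$ differs from its model version
by $e^{-t}$ times an operator in $\partial_t,D$ with bounded coefficients.
\end{enumerate}

We write the unknown metric as $g=\rho^2(\tilde g+h)$. On both space-times we
name the components of $h$ by
\begin{equation}\label{comp}
\begin{gathered}
h(e_0,e_0)=-2a,\qquad h(e_0,\cdot)|_N=n(\beta,\cdot),\qquad h|_N=\rho^{-2}F,\\
h(e_I,e_J)=2u\,\delta_{IJ}+h^\circ_{IJ},\qquad
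h(e_I,\cdot)|_{\RR\oplus TN}=A^I_0dt+A^I_N,
\end{gathered}
\end{equation}
with $h^\circ$ trace free. Thus $F$ is the perturbation of $c$. \emph{Norms of
$F$ always mean norms of $\rho^{-2}F$}, and we put $\tau=\tr_cF$. For a vector
field $\xi=\xi^0e_0+\eta^Ie_I+X$ on the model, with $X$ tangent to $N$, the
tensor $\mathcal K\xi:=\rho^{-2}\Lie_\xi g_\infty$ has components
\begin{equation}\label{gauge}
\begin{gathered}
a=\partial_t\xi^0+X(w),\quad \beta=\partial_tX-\nabla\xi^0,\quad F=\Lie_Xc,
\quad u=\xi^0+X(w),\\
A_0^I=(\partial_t-1)\eta^I,\quad A^I_N=d\eta^I,\quad h^\circ=0 .
\end{gathered}
\end{equation}

For $0<\alpha\leq1$, the space $H^k_\alpha(\Sigma)$ is defined by the norm
\begin{equation}\label{norm}
\|v\|_k^2=\sum_{j\leq k}\int_\Sigma|D^jv|^2\rho^{2\alpha+1}d\Omega\,dn,
\qquad \rho^{2\alpha+1}dn=\rho^{2\alpha}s\,dx\,d\psi .
\end{equation}
We define $H^k_\alpha(N)$ in the same way, with the same notation for the norm,
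and $H^\infty_\alpha=\bigcap_kH^k_\alpha$. Since $\bar g_0=\rho^2(d\Omega^2+n)$,
these are the usual weighted spaces of $(\Sigma,\bar g_0)$, in which each
derivative gains a factor $\rho^{-1}$. Averaging over the rotations in $\psi$
splits a tensor into a \emph{radial} part and a part of \emph{zero mean}.

\begin{Lemma}\label{sob}
(i) On $\Sigma$ we have $|v|\lesssim\rho^{-\alpha}\|v\|_3$ and
$\|v\|_j\lesssim\|v\|_0^{1-j/k}\|v\|_k^{j/k}$ for $j\leq k$. Moser's product,
commutator and composition estimates hold in $H^k_\alpha$.

(ii) Elliptic regularity holds in the scale $H^k_\alpha$ for uniformly strongly
elliptic systems with bounded coefficients. For such a system $\mathcal P$ of
order two, $\|v\|_{k+2}\lesssim\|\mathcal Pv\|_k+\|v\|_0$.

(iii) If $v$ has zero mean, then $\|\rho v\|_k\lesssim\|v\|_{k+1}$.

(iv) For functions $v\in H^1_\alpha(N)$,
\begin{equation}\label{hardy}
\int(2\alpha\rho^{-2}+\alpha^2s^2)v^2\rho^{2\alpha+1}dn\leq\|\nabla v\|_0^2,
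\quad\text{hence}\quad \alpha\|v\|_0\leq\|\nabla v\|_0 .
\end{equation}
\end{Lemma}

{\it Proof.} Cover $N$ by $\{x<2\}$ and the annuli $\{|x-j|<1\}$, $j\geq2$. The
universal covers of the annuli have uniformly bounded geometry. In the $j$-th
cover, take a piece made of about $1/b(j)$ fundamental domains. Its size is
comparable to $1$, and the integral over it of a lifted function is comparable
to the integral over the annulus for $dx\,d\psi$. The weight varies by a bounded
factor on each annulus. So the usual local inequalities on these pieces can be
summed over $j$, which gives (i) and (ii).

For (iii), Fourier series on each circle give
$\|\rho v\|_0\leq\|\rho\Lie_{\partial_\psi}v\|_0$. Since
$|\partial_\psi|+|\nabla\partial_\psi|\lesssim\rho^{-1}$, the right side is
$\lesssim\|v\|_1$. The same applies to the derivatives of $v$. For (iv), expand
$\|\nabla v+\alpha v\nabla w\|_0^2\geq0$ and use
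\begin{equation}\label{divw}
\dv_n(\rho^{2\alpha+1}\nabla w)=(2\rho^{-2}+2\alpha s^2)\rho^{2\alpha+1}.
\end{equation}
\fin

The field $\partial_\psi$ belongs to $H^\infty_\alpha(N)$ when $\alpha<1$. It is
the only obstruction to a Korn inequality.

\begin{Lemma}\label{korn}
Let $X\in H^1_\alpha(N)$ be a vector field. Assume either that $\alpha<1$ and $X$
is orthogonal to $\partial_\psi$ in $H^0_\alpha$, or that $\alpha=1$ and $X$ has
zero mean. Then $\|X\|_1\lesssim\|\rho^{-2}\Lie_Xc\|_0$.
\end{Lemma}

{\it Proof.} We have $\rho^{-2}\Lie_Xc=\Lie_Xn+2X(w)n$. Integration by parts in
$\|\Lie_Xn\|_0^2$ gives, for every $X$,
$\|X\|_1\lesssim\|\rho^{-2}\Lie_Xc\|_0+\|X\|_0$.
By Lemma \ref{sob}(iii), the zero mean part of $X$ has weighted $L^2$ norm
$O(e^{-R})\|X\|_1$ on $\{x\geq R\}$. For a radial field
$X=X^1\partial_x+\chi\partial_\psi$, in the frame
$(\partial_x,b^{-1}\partial_\psi)$,
\begin{equation}\label{radK}
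(\rho^{-2}\Lie_Xc)_{11}=2\rho^{-1}(\rho X^1)',\qquad
(\rho^{-2}\Lie_Xc)_{12}=b\chi' .
\end{equation}
We integrate these relations outwards from a point of $[1,2]$, and average over
this point. After multiplication by the weight, the kernels are bounded by
$Ce^{-(1-\alpha)(x-x_1)}$ for $x_1\leq x$, so Young's inequality applies if
$\alpha<1$. In both cases of the lemma we obtain, for $R$ large,
$$
\|X\|_1\lesssim\|\rho^{-2}\Lie_Xc\|_0+\|X\|_{L^2(x\leq R)} .
$$
If the lemma failed, this estimate and Rellich's theorem would produce a non-zero
Killing field of $c$ satisfying its hypothesis. But a Killing field preserves
$K_c=3\rho^{-4}$. It is therefore of the form $\chi\partial_\psi$, with $\chi$
constant.
\fin

\section{The Cauchy problem in a non-local wave gauge}

From now on $0<\alpha<1$ is fixed. We first construct a left inverse of
$\mathcal K$, modulo $\partial_\psi$. For a symmetric tensor $h$ with components
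(\ref{comp}) we define, at each fixed $(t,\omega)$, a vector field
$\Pi h=(\xi^0,\eta,X)$ as follows:
\begin{itemize}
\item $X$ minimizes $\|\rho^{-2}(F-\Lie_Xc)\|_0$ among the fields of
$H^1_\alpha(N)$ orthogonal to $\partial_\psi$ in $H^0_\alpha(N)$;
\item $\eta^I$ minimizes $\|A^I_N-d\eta^I\|_0$ in $H^1_\alpha(N)$;
\item $\xi^0=u-X(w)$.
\end{itemize}
By Lemma \ref{korn} and (\ref{hardy}) the minimizers exist, are unique and depend
linearly on $h$. Their Euler equations are uniformly elliptic. Hence
\begin{equation}\label{Pi}
\Pi=\Pi_0+\Pi_1,\qquad \Pi_0h=(u,0,0),\qquad
\Pi_1:H^k_\alpha(N)\to H^{k+1}_\alpha(N)\ \text{ for all }k\geq0 .
\end{equation}
The operator $\Pi$ involves no time derivative, and it commutes with $\partial_t$
and $\nabla^S$. On the model, (\ref{gauge}) shows that
$\Pi\mathcal K\xi=\xi-\zeta(t)\partial_\psi$, where $\zeta\partial_\psi$ is the
orthogonal projection of $\xi$ on $\partial_\psi$.

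Let $\Gamma(g)^\lambda=g^{\mu\sigma}(\Gamma^\lambda_{\mu\sigma}(g)
-\Gamma^\lambda_{\mu\sigma}(\tilde g))$, so that
$\Gamma(g_0)=-3\rho^{-2}\nabla w$. We introduce
\begin{equation}\label{L}
L=-\Delta-3\nabla_{\nabla w},\qquad
Z(\xi^0,\eta,X)=\left(4\xi^0,\ 3\eta,\ K_nX-3\nabla_X\nabla w+6X(w)\nabla w\right).
\end{equation}
The operator $L$ is symmetric for the measure $\rho^3dn=\rho\,dc$, and $Z$ is a
bounded coefficient. Our gauge condition is
\begin{equation}\label{W}
W(h):=\rho^2\left(\Gamma(g)-\Gamma(g_0)\right)-(Z+2)\Pi h=0 .
\end{equation}
We denote by $W_\infty$ the linearization of $W$ on the model. The next lemma is
the reason for this choice.

\begin{Lemma}\label{puregauge}
Write $\xi=\xi_\perp+\zeta(t)\partial_\psi$ with $\xi_\perp=\Pi\mathcal K\xi$.
Then
\begin{equation}\label{gaugeeq}
-W_\infty\mathcal K\xi=\left[(\partial_t+1)^2+L+1\right]\xi_\perp
+(\ddot\zeta+2\dot\zeta)\partial_\psi .
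\end{equation}
\end{Lemma}

{\it Proof.} Under the variation $\Lie_\xi g_\infty$, the connection of
$g_\infty$ varies by $\Lie_\xi\tilde\nabla$ plus the Lie derivative of the
difference of the two connections. Taking the trace and adding the variation of
the inverse metric, we find
$$
\delta\Gamma=\rho^{-2}\left(\tilde\square\xi+\Ric(\tilde g_\infty)\xi\right)
+[\xi,-3\rho^{-2}\nabla w].
$$
Here $\tilde\square\xi=(-\partial_t^2-2\partial_t+\Delta)\xi+(2\xi^0,\eta,0)$ and
$\Ric(\tilde g_\infty)\xi=(2\xi^0,2\eta,K_nX)$. Therefore
$\rho^2\delta\Gamma=-(\partial_t^2+2\partial_t+L)\xi+Z\xi$. As $\partial_\psi$ is
a Killing field, $(Z-L)\partial_\psi=0$. Subtracting $(Z+2)\xi_\perp$ gives
(\ref{gaugeeq}).
\fin

By \emph{vacuum data} we mean a Riemannian metric $\bar g$ and a symmetric tensor
$\bar k$ on $\Sigma$ which satisfy the vacuum constraint equations, and such that
$\rho^{-2}(\bar g-\bar g_0)$ and $\rho^{-1}\bar k$ belong to
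$H^\infty_\alpha(\Sigma)$. We put
\begin{equation}\label{eps}
\varepsilon_S=\|\rho^{-2}(\bar g-\bar g_0)\|_{S+1}+\|\rho^{-1}\bar k\|_S,
\qquad
\mathcal N_j(t)=\|h(t)\|_j+\|\partial_th(t)\|_j .
\end{equation}

\begin{Proposition}\label{cauchy}
There exist $\delta,C_*>0$, depending only on $\alpha$, with the following
property. If $\varepsilon_5$ is small enough, the vacuum data have a local
development $g=\rho^2(\tilde g+h)$ with
$h\in C^\infty([0,T);H^\infty_\alpha(\Sigma))$ and $W(h)=0$. As long as
$\mathcal N_5\leq\delta$, this solution can be continued, and for every $S\geq5$
\begin{equation}\label{top}
\mathcal N_S(t)\leq C_S\,\varepsilon_S
\exp\left(C_*t+C_S\int_0^t\mathcal N_5\right).
\end{equation}
\end{Proposition}

{\it Proof.} We solve the reduced equation
$\Ric(g)=\frac12\Lie_{\rho^{-2}W(h)}g$. Recall that
$\Ric(g)-\frac12\Lie_{\Gamma(g)}g$ equals
$-\frac12g^{\lambda\sigma}\tilde\nabla_\lambda\tilde\nabla_\sigma g$ up to terms
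of order one in $g$. All the terms of the reduced equation are invariant under a
constant rescaling of $\rho$, so $\rho$ enters only through $dw$. After division
by the coefficient of $\partial_t^2h$, the equation reads
\begin{equation}\label{red}
\Big(\partial_t^2-\frac{\Delta_{S^2}}{\cosh^2t}-\Delta\Big)h
=H^{\lambda\sigma}(h)\partial_\lambda\partial_\sigma h+\mathcal B(U)+\mathcal Q(U),
\qquad U=(h,\partial h,\Pi h,\partial\Pi h).
\end{equation}
The $H^{\lambda\sigma}$ are scalar, with $H^{00}=0$ and $H(0)=0$. The map
$\mathcal B$ is linear, and $\mathcal Q$ is smooth and vanishes to second order at
$U=0$. All have bounded coefficients.

We begin with the a priori estimate. Put
$$
E_j=\|\partial D^jh\|_0^2+\|D^jh\|_0^2,\qquad
\mathcal E_j=E_0+\dots+E_j,\qquad \mathcal E_{-1}=0 .
$$
Below, $C$ is independent of $j$. We claim that
\begin{equation}\label{key}
\|D^j\mathcal B(U)\|_0\leq CE_j^{1/2}+C_j\mathcal E_{j-1}^{1/2}.
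\end{equation}
Terms in which a derivative falls on a coefficient, or which come from reordering
derivatives, are of lower order. This settles the contributions of $h$,
$\partial h$ and $\Pi_0$. For $\Pi_1$, consider $(\nabla^S)^i\nabla^l$ with
$i+l=j$, and recall that $\Pi_1$ commutes with $\partial_t$ and $\nabla^S$. If
$l=0$, we only use the norm of $\Pi_1:H^0_\alpha(N)\to H^1_\alpha(N)$, and we get
$CE_j^{1/2}$. If $l\geq1$, the gain of one derivative in (\ref{Pi}) gives
$C_j\mathcal E_{j-1}^{1/2}$. This proves (\ref{key}).

The commutator of $D^j$ with the left side of (\ref{red}) consists of curvature
terms of order at most $j$. Each term of order $j$ contains a $\nabla$, or a
$\nabla^S$ with the factor $\cosh^{-2}t$. So this commutator is bounded by
$C_j\mathcal E_{j-1}^{1/2}$. Since $H^{00}=0$, Lemma \ref{sob}(i) bounds
$D^j\mathcal Q(U)$ and $[D^j,H^{\lambda\sigma}\partial_\lambda\partial_\sigma]h$
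in $H^0_\alpha$ by $C_j\mathcal N_5\mathcal E_j^{1/2}$.

We apply $D^j$ to (\ref{red}), multiply by $\rho^{2\alpha+1}\partial_tD^jh$ and
integrate. Let $\tilde E_j$ be $E_j$ corrected by the usual term in $H$. If
$\delta$ is small, independently of $j$, then $E_j/2\leq\tilde E_j\leq2E_j$. The
logarithmic derivative of the weight is bounded, and we obtain
$$
\frac d{dt}\tilde E_j\leq C\tilde E_j+C_j\mathcal E_{j-1}
+C_j\mathcal N_5\mathcal E_j .
$$
Given $S$, choose $\varpi_0,\dots,\varpi_S>0$ such that
$2\sum_{j>i}\varpi_jC_j\leq\varpi_i$ for all $i$. Then
$\tilde{\mathcal E}=\sum\varpi_j\tilde E_j$ satisfies
$\frac d{dt}\tilde{\mathcal E}\leq(C+1+C_S\mathcal N_5)\tilde{\mathcal E}$. This
gives (\ref{top}), provided that $\mathcal E_S(0)^{1/2}\lesssim\varepsilon_S$.

We prescribe at $t=0$
$$
h(e_0,\cdot)=0,\qquad h|_\Sigma=\rho^{-2}(\bar g-\bar g_0),\qquad
\partial_th|_\Sigma=2\rho^{-1}\bar k .
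$$
Since $\Pi h$ contains no time derivative, the condition $W(h)=0$ at $t=0$
determines $\partial_th(e_0,\cdot)$, as in the usual wave gauge. These data
satisfy $\mathcal E_S(0)^{1/2}\lesssim\varepsilon_S$.

By (\ref{Pi}), the non-local terms of (\ref{red}) obey the same Sobolev estimates
as local terms of order one. The standard iteration scheme for quasilinear wave
equations therefore gives a local solution in $H^6_\alpha\times H^5_\alpha$. The
a priori estimate gives its higher regularity and its continuation. Finally, by
the Bianchi identity $\rho^{-2}W(h)$ solves a homogeneous linear wave equation
for $g$, whatever the gauge source is. Its Cauchy data vanish by the constraints,
as in \cite{cb}. Hence $W(h)=0$ and $\Ric(g)=0$.
\fin

\section{Spectral analysis of the linearized equations}

In this section and the next we work on the model. Let $\mathcal Rh$ be the
derivative of $\Ric$ at $g_\infty$ in the direction $\rho^2h$. Then
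$\mathcal R\mathcal K=0$. The operator $\mathcal R$ commutes with the rotations
in $\psi$ and with $O(2)$ acting on $y$. So it preserves the \emph{tensor part}
$h^\circ$, the \emph{vector part} $A^I$ and the \emph{scalar part}
$(a,\beta,F,u)$, as well as their radial and zero mean parts.

For a metric $q$ and a function $r>0$ on $N$, consider the warped product
$q+r^2g_{dS^3}$. Its Ricci tensor along $N$ is $K_qq-3r^{-1}\nabla^qdr$. Its
Einstein tensor along $dS^3$ is $-\frac12\mathcal Y\,r^2g_{dS^3}$, where
$$
\mathcal Y=2K_q-4r^{-1}\Delta_qr-2r^{-2}|dr|_q^2+2r^{-2}.
$$
Let $P(F,u)$ and $Y(F,u)$ be the derivatives of $K_qq-3r^{-1}\nabla^qdr$ and of
$\mathcal Y$ at $(c,\rho)$, in the direction $(F,\rho u)$. We also put
\begin{equation}\label{defs}
\begin{gathered}
\mathcal DF=\rho^{-1}\dv_c\left(\rho(F+\tau c)\right),\qquad
\kappa=\tfrac12(\partial_tF-\Lie_\beta c),\\
\Theta=(\partial_t+1)u+\tfrac12\partial_t\tau-a-\rho^{-1}\dv_c(\rho\beta).
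\end{gathered}
\end{equation}
We write $\langle\cdot,\cdot\rangle$ for the scalar product of $L^2(\rho^3dn)$,
that is of $H^0_1(N)$, and $d^*$ for the corresponding adjoint of $d$. The
computations behind the next lemma are given in the Appendix.

\begin{Lemma}\label{eqs}
Let $f=\mathcal Rh$ and $G=f-\frac12(\tr f)\tilde g_\infty$. The tensor part
satisfies
\begin{equation}\label{tens}
(\partial_t^2+2\partial_t+L)h^\circ=2f^\circ .
\end{equation}
For the vector part we drop the index $I$ and put $E=(\partial_t-1)A_N-dA_0$.
Then
\begin{equation}\label{vect}
d^*E=-2f(e_I,e_0),\qquad (\partial_t+3)E+d^*dA_N=2f(e_I,\cdot)|_N .
\end{equation}
The scalar part satisfies
\begin{align}
\rho^2Y(F,u)+4\Theta&=2G(e_0,e_0),\label{ham}\\
\mathcal D\kappa-2d\Theta&=f(e_0,\cdot)|_N,\label{mom}\\
\rho^{-2}(\partial_t+2)\kappa+P(F,u)
-\left(\nabla^cd+2\,dw\odot d\right)(a-u)&=f|_N,\label{evol}
\end{align}
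where $\odot$ is the symmetrized product. Moreover
\begin{equation}\label{Y}
Y(F,u)=\rho^{-3}\dv_c(\rho^3\mathcal DF)
+4\rho^{-2}(L-1)\left(u+\tfrac12\tau\right).
\end{equation}
\end{Lemma}

For the fields of zero mean, the natural gauge is $\mathcal DF=0$, $u=-\tau/2$.
Then $Y=0$, and we shall see that $F$ is governed by the operator
$\partial_t^2+2\partial_t+\mathcal M$, where
$$
\mathcal MF=2\rho^2P(F,-\tau/2).
$$
Thus $\mathcal M$ is the squared de Sitter mass of the scalar modes. We use the
scalar product
$$
\lla F,\hat F\rra=\int_N\left(\langle F,\hat F\rangle_c+\tau\hat\tau\right)\rho\,dc,
\quad\text{for which}\quad
\lla F,\Lie_Xc\rra=-2\int_N\mathcal DF(X)\rho\,dc .
$$
So $\mathcal DF=0$ means that $F$ is orthogonal to the Lie derivatives of $c$.

\begin{Lemma}\label{specL}
On functions proportional to $\cos m\psi$ or $\sin m\psi$ we have $L\geq4m^2$.
On each of the two spaces with $m=1$, the spectrum of $L$ is discrete, the ground
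state has a positive radial profile, and the second eigenvalue exceeds $13$.
\end{Lemma}

{\it Proof.} On these functions
$L=-(\sinh2x)^{-1}\partial_x\sinh2x\,\partial_x+m^2b^{-2}$, and $b^{-2}\geq4$.
For $m=1$, conjugation by $(\sinh2x)^{1/2}$ turns $L$ into $-\partial_x^2+V_1$ on
$(0,\infty)$, with
$$
V_1=3+\sinh^2x+\frac3{4\sinh^2x}+\frac1{4\cosh^2x}.
$$
We have $\sinh^{-2}x\geq x^{-2}-\frac13$ and
$\sinh^2x\geq x^2+\frac13x^4\geq3x^2-3$. Hence
$V_1\geq\frac3{4x^2}+3x^2-\frac14$. The radial oscillator
$-\partial_x^2+\frac3{4x^2}+3x^2$ has eigenvalues $4\sqrt3\,(j+1)$, $j\geq0$. By
the min-max principle, the second eigenvalue of $L$ is at least
$8\sqrt3-\frac14>13$. The statement on the ground state follows from
Sturm-Liouville theory.
\fin

\begin{Proposition}\label{gap}
Consider fields of zero mean in $H^\infty_1(N)$.

(i) On the one-forms with $d^*A=0$, the operator $d^*d$ is symmetric and
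$d^*d\geq4$.

(ii) On the tensors with $\mathcal DF=0$, the operator $\mathcal M$ is symmetric
for $\lla\cdot,\cdot\rra$, and $\lla\mathcal MF,F\rra\geq\lla F,F\rra$.

On these subspaces, both operators coincide with $-\Delta$ up to first order
operators with bounded coefficients.
\end{Proposition}

{\it Proof.} (i) Let $\eta$ be the function of zero mean with
$\partial_\psi\eta=A(\partial_\psi)$. By Cartan's formula,
$\Lie_{\partial_\psi}(A-d\eta)=dA(\partial_\psi,\cdot)$. As $A$ is orthogonal to
$d\eta$, we get in $H^0_1$
$$
\|A\|\leq\|A-d\eta\|\leq\|dA(\partial_\psi,\cdot)\|=\|b\,dA\|\leq\tfrac12\|dA\|.
$$

(ii) We identify a pair $(F,u)$ with the perturbation $F+2u\rho^2g_{dS^3}$ of the
warped product. Let $\delta G(F,u)$ be the corresponding variation of the
Einstein tensor, and put
$$
\mathcal V\big((F,u),(\hat F,\hat u)\big)=\int_N\big\langle\delta G(F,u),
\hat F+2\hat u\rho^2g_{dS^3}\big\rangle_{g_\infty}\,\rho^3dc .
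$$
We write $\mathcal V(F,u)$ for the associated quadratic form. Since $g_\infty$ is
Ricci flat, $\mathcal V$ is symmetric, and the pairs $(\Lie_Xc,X(w))$ lie in its
kernel. It is the Hessian at $(c,\rho)$ of the reduced Hilbert action
$-\int(2r^3K_q+6r|dr|_q^2+6r)\,dq$. Taking $q=e^{2\lambda}c$ and $r=\rho$ in this
action gives
\begin{equation}\label{V1}
\mathcal V(2\lambda c,0)=-24\langle\lambda,\lambda\rangle .
\end{equation}
By the definition of $Y$,
$\mathcal V((F,u),(0,\hat u))=-3\int\hat u\,Y(F,u)\rho^3dc$. With (\ref{Y}) this
gives
\begin{equation}\label{V2}
\mathcal V(F,u)=\mathcal V(F,0)-6\int u\,Y(F,0)\rho^3dc
-12\langle u,(L-1)u\rangle .
\end{equation}
Finally, if $\hat u=-\hat\tau/2$, the trace reversal of
$\hat F+2\hat u\rho^2g_{dS^3}$ is $\hat F+\hat\tau c$, with no component along
$dS^3$. Moving the trace reversal from $\delta G$ to this tensor, we obtain
\begin{equation}\label{V3}
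\mathcal V\big((F,-\tau/2),(\hat F,-\hat\tau/2)\big)
=\tfrac12\lla\mathcal MF,\hat F\rra .
\end{equation}
In particular $\mathcal M$ is symmetric.

For $F$ of zero mean, let $\mathcal V_*(F)$ be the maximum of $\mathcal V(F,u)$
over $u$ of zero mean. Since $L-1\geq3$ on such functions, (\ref{V2}) shows that
the maximum is attained where $Y(F,u)=0$, and that $\mathcal V_*$ is continuous
on $H^2_1$. It is invariant under $F\mapsto F+\Lie_Xc$, for
$X\in H^\infty_1$ of zero mean. If $\mathcal DF=0$, then (\ref{Y}) and
(\ref{V3}) give $\mathcal V_*(F)=\frac12\lla\mathcal MF,F\rra$.

We estimate $\mathcal V_*$ in the conformal gauge. By (\ref{Y}),
$Y(2\lambda c,0)=-2\Delta_c\lambda+4\rho^{-2}\lambda$. Since
$\Delta_c\rho^3=6\rho$, we have
$\int\lambda\,\Delta_c\lambda\,\rho^3dc=-\langle\lambda,(L-3)\lambda\rangle$. We
take the test function $u=-\lambda/2$ in (\ref{V2}) and use (\ref{V1}):
\begin{equation}\label{V4}
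\mathcal V_*(2\lambda c)\geq\big\langle\lambda,
\left[-24+6(L-1)-3(L-1)\right]\lambda\big\rangle
=3\langle\lambda,(L-9)\lambda\rangle .
\end{equation}

Now let $\mathcal DF=0$, and let $F_j$ be radial cut-offs of $F$ with compact
support, converging to $F$ in $H^2_1$. The function
$z=e^{\rho}\tanh(x/2)e^{i\psi}$ is a global conformal coordinate, with
$c=s^2|z|^{-2}|dz|^2$. The trace free part of the equation $\Lie_Xc=F_j$ is a
$\bar\partial$ equation for the component $X^z$, with compactly supported right
side. The Cauchy transform solves it with $X^z=O(|z|^{-1})$, so that $X$ and its
derivatives decay faster than any power of $\rho$. Removing the mean, we get
$$
F_j=2\lambda_jc+\Lie_{X_j}c,
$$
with $\lambda_j,X_j\in H^\infty_1$ of zero mean. We are still free to add to $X_j$
the conformal Killing fields $\partial_{\operatorname{Re}z}$ and
$\partial_{\operatorname{Im}z}$. This changes $\lambda_j$ by multiples of
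$$
(1-\rho^{-3})|z|^{-1}\cos\psi,\qquad (1-\rho^{-3})|z|^{-1}\sin\psi .
$$
These functions have a positive radial profile. We can therefore make $\lambda_j$
orthogonal to the two ground states of Lemma \ref{specL}. Since $4m^2>13$ for
$m\geq2$, that lemma gives
$\langle\lambda_j,L\lambda_j\rangle\geq13\langle\lambda_j,\lambda_j\rangle$. By
(\ref{V4}),
$$
\mathcal V_*(F_j)\geq12\langle\lambda_j,\lambda_j\rangle
=\tfrac12\lla2\lambda_jc,2\lambda_jc\rra .
$$
As $F$ is orthogonal to $\Lie_{X_j}c$, the Cauchy-Schwarz inequality yields
$\lla F,F_j\rra^2\leq2\mathcal V_*(F_j)\lla F,F\rra$. Letting $j\to\infty$ proves
the inequality in (ii).

For the last assertion, $d^*d=d^*d+dd^*$ on the forms in (i). For $\mathcal M$,
modulo first order terms,
$$
2P(F,u)=-\Delta_cF+2\operatorname{sym}\nabla^c\dv_cF-\nabla^cd\tau-6\nabla^cdu .
$$
If $\mathcal DF=0$, then $\dv_cF=-d\tau$ modulo terms of order zero. With
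$u=-\tau/2$ the last three terms cancel.
\fin

\section{Asymptotics of the linearized fields}

We fix $0<\gamma<\alpha$. Let $h\in C^\infty([0,T];H^\infty_\alpha(N))$ be an
\emph{arbitrary} symmetric tensor on the model, and let $f=\mathcal Rh$. We put
$$
|v(t)|_k=\sum_{i+j\leq k}\|\partial_t^iv(t)\|_j,\qquad
\mathcal I_k=|h(0)|_k+\sup_{0\leq t\leq T}e^{\gamma t}
\big(|\mathcal Rh(t)|_k+|W_\infty h(t)|_k\big).
$$
Consider a field $v\in C^\infty([0,T];H^\infty_\alpha)$ that depends linearly on
$h$. We call it \emph{admissible} if for every $k$ there exist $k'$ and $C$,
independent of $h$ and $T$, with $|v(0)|_k\leq C|h(0)|_{k'}$. We call it
\emph{controlled} if, in the same sense,
$$
\sup_{0\leq t\leq T}e^{\gamma t}|v(t)|_k\leq C\,\mathcal I_{k'} .
$$
Thus $h$ is admissible, $f$ and $W_\infty h$ are controlled, and our aim is to
show that $h$ is controlled. Because a finite loss of derivatives is allowed, we
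have the following rules.

\begin{enumerate}
\item[(R1)] Both classes are preserved by $\Pi$, by averaging in $\psi$, and by
differential operators with bounded coefficients. If $v$ is admissible and
$(\partial_t+\lambda)v$ is controlled for some $\lambda\geq1$, then $v$ is
controlled.

\item[(R2)] For fields of zero mean, we may replace $\alpha$ by $1$ in the norms
of $v$. This is Lemma \ref{sob}(iii).

\item[(R3)] The components of a radial tensor in the frame
$(\partial_x,b^{-1}\partial_\psi)$ extend as even or odd functions of $x\in\RR$.
We may measure them with the norms
$(\sum_{j\leq k}\int_\RR|\partial_x^jv|^2\rho^{2\alpha}dx)^{1/2}$. Near $x=0$ this
follows from the Sobolev inequality, and from the fact that an even $C^{2k}$
function is a $C^k$ function of $x^2$. The same applies to radial functions on
$\RR^4$. Both classes are preserved by division by $s$ of a function vanishing at
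$0$, and by the maps
$$
v\mapsto\rho^{-j}\int_0^x\rho^jv\quad(j\geq1),\qquad
v\mapsto\int_x^\infty v\quad(v\text{ odd}).
$$
Indeed, after multiplication by the weight, the kernels decay like
$e^{-(j-\alpha)|x-x_1|}$ and $e^{-\alpha|x-x_1|}$.
\end{enumerate}

\begin{Lemma}\label{wave}
(i) Consider $N$ with the measure $d\mu=\rho^3dn$ or $d\mu=\rho\,dn$, or $\RR^4$
with the metric $dx^2+s^2d\Omega_3^2$ and its Riemannian measure $d\mu$. Let
$\Delta_\mu$ be the Laplacian symmetric for $d\mu$, and let $V\geq0$ be a bounded
coefficient independent of $t$. Define the norms of $v$ with the measure
$\rho^{2\alpha-2}d\mu$. If $v$ is admissible and
$[(\partial_t+1)^2-\Delta_\mu+V]v$ is controlled, then $v$ is controlled.

(ii) Let $\mathcal A$ be $d^*d-4$ or $\mathcal M-1$, and let $v$ take its values
in the corresponding subspace of Proposition \ref{gap}. If $v$ is admissible and
$[(\partial_t+1)^2+\mathcal A]v$ is controlled, then $v$ is controlled.
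\end{Lemma}

{\it Proof.} (i) Let $\phi$ be the source and $\tilde v=e^tv$. Put
$$
\mathcal E=\int\left(|\partial_t\tilde v|^2+|\nabla\tilde v|^2
+V|\tilde v|^2\right)\rho^{2\alpha-2}d\mu .
$$
Since $|\nabla\rho^{2\alpha-2}|\leq2(1-\alpha)\rho^{2\alpha-2}$, we have
\begin{equation}\label{energy}
\frac{d\mathcal E}{dt}\leq2(1-\alpha)\mathcal E+2e^t\|\phi\|_0\,\mathcal E^{1/2}.
\end{equation}
As $\gamma<\alpha$, it follows that
$\mathcal E^{1/2}\lesssim e^{(1-\gamma)t}\mathcal I_{k'}$. Integrating
$\partial_t\tilde v$ in time, we obtain
$\|v\|_0\lesssim e^{-\gamma t}\mathcal I_{k'}$. The same argument applies to each
$\partial_t^iv$. The spatial derivatives are then estimated by induction, using
the equation and the elliptic estimate for $\Delta_\mu$.

(ii) By (R2) we can use the weight $\alpha=1$. By Proposition \ref{gap}, the
energy $\|\partial_t\tilde v\|^2+\langle\mathcal A\tilde v,\tilde v\rangle$, taken
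for the appropriate scalar product, dominates $\|\partial_t\tilde v\|^2$. It
satisfies (\ref{energy}) with $\alpha=1$. We conclude as before, using the last
assertion of Proposition \ref{gap} for the elliptic estimate.
\fin

We first prove decay modulo gauge.

\begin{Proposition}\label{modgauge}
There exists an admissible vector field $\xi$ such that $h-\mathcal K\xi$ is
controlled.
\end{Proposition}

{\it Proof.} We treat the five parts of $h$ separately. Subtracting
$\mathcal K\xi$ with $\xi$ admissible leaves $f$ unchanged and keeps $h$
admissible. We do so without changing notation.

\smallskip
{\it 1. The tensor part.} We have $L\rho^{-1}=(1+\rho^{-2})\rho^{-1}$. So
(\ref{tens}) gives, for $v=\rho h^\circ$ and $d\mu=\rho\,dn$,
$$
\left[(\partial_t+1)^2-\Delta_\mu+\rho^{-2}\right]v=2\rho f^\circ .
$$
By Lemma \ref{wave}(i), $h^\circ$ is controlled.

\smallskip
{\it 2. The vector part of zero mean.} The operator $L=d^*d\geq4$ is invertible
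on functions of zero mean. Taking $\eta=L^{-1}d^*A_N$ in (\ref{gauge}), we may
assume that $d^*A_N=0$. The first equation of (\ref{vect}) says that $LA_0$ is
controlled, hence so is $A_0$. The second one then says that
$[(\partial_t+1)^2+d^*d-4]A_N$ is controlled. We apply Lemma \ref{wave}(ii).

\smallskip
{\it 3. The radial vector part.} Write $A_N=A_1dx+\chi b^2d\psi$, with $A_1$ odd
and $\chi$ even. Taking $\eta=-\int_x^\infty A_1$, we may assume that $A_1=0$. The
$dx$ component of (\ref{vect}) says that $(\partial_t+3)A_0'$ is controlled. By
(R1) and (R3), $A_0'$ and $A_0$ are controlled. Next,
$$
d^*d(\chi b^2d\psi)=\left(4\chi-s^{-3}(s^3\chi')'\right)b^2d\psi ,
$$
so the $d\psi$ component of (\ref{vect}) is
$$
(\partial_t+1)^2\chi-s^{-3}(s^3\chi')'=2b^{-2}f(e_I,\partial_\psi).
$$
The right side divided by $\rho$ is controlled, by (R3). This is a radial
equation on the four-dimensional manifold of Lemma \ref{wave}(i). Hence
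$\chi/\rho$ is controlled, and so is $A_N$.

\smallskip
{\it 4. The scalar part of zero mean.} By Lemma \ref{korn}, the Lax-Milgram
theorem and elliptic regularity, the map $X\mapsto\mathcal D\Lie_Xc$ is an
isomorphism from $H^{k+2}_1$ onto $H^k_1$ on fields of zero mean. So we can choose
$X$ to get $\mathcal DF=0$, and then $\xi^0$ to get $u=-\tau/2$. Now $Y(F,u)=0$ by
(\ref{Y}), and (\ref{ham}) shows that $\Theta$ is controlled. By (\ref{mom}),
$\mathcal D\kappa=-\frac12\mathcal D\Lie_\beta c$ is controlled, hence so is
$\beta$. In this gauge $\Theta=u-a-\rho^{-1}\dv_c(\rho\beta)$, so $a-u$ is
controlled. Equation (\ref{evol}) then says that
$[(\partial_t+1)^2+\mathcal M-1]F$ is controlled. By Lemma \ref{wave}(ii), $F$ is
controlled, and so are $u$ and $a$.

\smallskip
{\it 5. The radial scalar part.} Integrating (\ref{radK}) from $x=0$ and using
(R3), we find an admissible $X$ that removes the components $11$ and $12$ of $F$.
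We then choose $\xi^0$ to remove $u$. Thus
$$
u=0,\qquad F=2\sigma s^2d\psi^2,\qquad
\beta=\beta^1\partial_x+\vartheta\,\partial_\psi .
$$
The functions $\sigma,a,\vartheta$ are even, $\beta^1$ is odd, and
$\sigma|_{x=0}=0$ because $F$ is smooth. Subtracting
$\mathcal K(\zeta\partial_\psi)$ with $\zeta(t)=\int_0^t\vartheta|_{x=0}$, we may
also assume that $\vartheta|_{x=0}=0$.

Put $\Xi=(\partial_t+2)\beta^1+a'$. The diagonal components of (\ref{evol}) are
\begin{equation}\label{f12}
\begin{aligned}
f_{11}&=-\sigma''-(2\nu-s)\sigma'-\rho^{-1}(\rho\Xi)',\\
f_{22}&=(\partial_t^2+2\partial_t)\sigma-\sigma''-2(\nu+s)\sigma'-\nu\Xi .
\end{aligned}
\end{equation}
Since $\rho^3s\nu=\rho$, we can eliminate $\Xi$. As checked in the Appendix, the
even function $v=2(\rho^3s\sigma)'/\sinh^2x$ satisfies the master equation
\begin{equation}\label{master}
(\partial_t+1)^2v-s^{-3}(s^3v')'+\frac3{\rho^2}v
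=\frac2{\sinh^2x}\left[(\rho^3sf_{22})'-\rho f_{11}\right].
\end{equation}
The bracket is even, and it vanishes at $x=0$ because $f_{11}=f_{22}$ there. So
the right side divided by $\rho$ is controlled. Likewise $v/\rho$ is admissible.
By Lemma \ref{wave}(i) on $\RR^4$, $v/\rho$ is controlled. By (R3), so is
$$
\sigma=\frac1{2s}\,\rho^{-3}\int_0^x\rho^3s^2\,\frac v\rho .
$$
Since $\Xi$ is odd, the first equation of (\ref{f12}) and (R3) show that $\Xi$ is
controlled.

Now (\ref{ham}) shows that $\Theta$ is controlled, hence so is
$a+\rho^{-1}\dv_c(\rho\beta)$. By (\ref{mom}), $\mathcal D\Lie_\beta c$ is
controlled. For a radial field,
\begin{equation}\label{radD}
\mathcal D\Lie_\beta c=4\left[\left(\rho^{-1}\dv_c(\rho\beta)\right)'
+\beta^1\right]dx+\frac{(s^3\vartheta')'}{\rho s^2}\,b\,d\psi .
\end{equation}
From the first component we deduce that $a'-\beta^1$ is controlled. Therefore
$(\partial_t+3)\beta^1=\Xi-(a'-\beta^1)$ is controlled, and so are $\beta^1$ and
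$a$. Integrating the second component twice from $x=0$, we see by (R3) that
$\vartheta'/\rho$ and $\vartheta/\rho$ are controlled. Hence so is $\beta$.
\fin

\begin{Theorem}\label{linear}
Let $0<\gamma<\alpha<1$. For every $k$ there exist $k'$ and $C$ such that, for
all $T>0$ and all $h\in C^\infty([0,T];H^\infty_\alpha(N))$,
$$
\sup_{0\leq t\leq T}e^{\gamma t}|h(t)|_k\leq C\Big(|h(0)|_{k'}
+\sup_{0\leq t\leq T}e^{\gamma t}
\big(|\mathcal Rh(t)|_{k'}+|W_\infty h(t)|_{k'}\big)\Big).
$$
\end{Theorem}

{\it Proof.} Let $\xi=\xi_\perp+\zeta\partial_\psi$ be given by Proposition
\ref{modgauge}. Both terms are admissible. The field
$W_\infty\mathcal K\xi=W_\infty h-W_\infty(h-\mathcal K\xi)$ is controlled. By
Lemma \ref{puregauge},
\begin{equation}\label{last}
\left[(\partial_t+1)^2+L+1\right]\xi_\perp
+(\ddot\zeta+2\dot\zeta)\partial_\psi\quad\text{is controlled.}
\end{equation}
We repeat the energy estimate of Lemma \ref{wave}(i) with $d\mu=\rho^3dn$ and
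$V=1$. The measure $\rho^{2\alpha-2}d\mu$ is that of $H^0_\alpha$, in which
$\xi_\perp$ and its time derivatives are orthogonal to $\partial_\psi$. So the
term containing $\zeta$ drops out, and we get
$\|\partial_t^i\xi_\perp\|_1\lesssim e^{-\gamma t}\mathcal I_{k'}$ for each $i$.

Next we take the scalar product of (\ref{last}) with $\partial_\psi$ in
$H^0_\alpha$ and integrate the term in $L$ by parts. This shows that
$(\ddot\zeta+2\dot\zeta)\partial_\psi$ is controlled. By (R1) so is
$\dot\zeta\partial_\psi$, and by Lemma \ref{wave}(i) so is $\xi_\perp$. According
to (\ref{gauge}), $\mathcal K(\zeta\partial_\psi)$ involves only $\dot\zeta$.
Hence $\mathcal K\xi$ is controlled, and so is $h$.
\fin

\section{Nonlinear stability}

We can now prove the main result. Vacuum data and their size $\varepsilon_S$ were
defined before Proposition \ref{cauchy}.

\begin{Theorem}\label{main}
Let $0<\gamma<\alpha<1$ and let $k\geq1$ be an integer. There exist an integer
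$S$ and constants $\varepsilon_0,C>0$ such that the following holds for all
vacuum data $(\bar g,\bar k)$ on $\Sigma=S^2\times\RR^2$ with
$\varepsilon:=\varepsilon_S\leq\varepsilon_0$.

(i) The future of $\Sigma$ in the maximal globally hyperbolic development is
isometric to $([0,\infty)\times\Sigma,g)$, where $g=g_0+\rho^2h$ is smooth and
\begin{equation}\label{decay}
\sum_{i+j\leq k}|\partial_t^iD^jh|\leq C\varepsilon\,e^{-\gamma t}\rho^{-\alpha}.
\end{equation}
The same holds for the past of $\Sigma$.

(ii) The development is causally geodesically complete.

(iii) Along each timelike geodesic $\rho$ is bounded, so every free observer
stays at a bounded distance from the bubble.
\end{Theorem}

{\it Proof.} Increasing $\gamma$ if necessary, we assume that $2\gamma>\alpha$.
We fix $\gamma_1\in(\gamma,\alpha)$. Let $k_0$ be the integer $k'$ given by
Theorem \ref{linear} for the rate $\gamma_1$ and the norm $|\cdot|_1$. Let $h$ be
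the solution of Proposition \ref{cauchy}.

For each $\omega\in S^2$, we regard $h$ as a tensor on the model. We have
$\Ric(g)=0$ and $W(h)=0$. By Taylor's formula and $(*)$, each of $\mathcal Rh$
and $W_\infty h$ is the sum of two terms. The first is $e^{-t}$ times a linear
differential expression in $h$. The second is a smooth function of $h$ and its
derivatives of order at most two, which vanishes to second order at $0$. Both
have bounded coefficients.

Equation (\ref{red}) expresses the higher time derivatives of $h$ through spatial
derivatives of $h$ and $\partial_th$. We also use Lemma \ref{sob}(i) and the
Sobolev inequality in $\omega$. In this way we find an integer $p\geq5$,
depending only on $k_0$ and $k$, such that as long as $\mathcal N_p\leq\delta$,
\begin{gather}
\sup_\omega\big(|\mathcal Rh|_{k_0}+|W_\infty h|_{k_0}\big)
\lesssim(e^{-t}+\mathcal N_p)\,\mathcal N_p,\label{src}\\
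\sup_\omega|h|_{k_0}+\sum_{i+j\leq k}\sup_\Sigma\rho^\alpha|\partial_t^iD^jh|
\lesssim\mathcal N_p .\label{pt}
\end{gather}
The constant $C_*$ of Proposition \ref{cauchy} does not depend on $S$. So we can
fix $S>p$ so large that $\theta=p/S$ satisfies
\begin{equation}\label{theta}
(1-\theta)\gamma_1-\theta C_*\geq\gamma .
\end{equation}

We may assume that $\varepsilon>0$. Let $[0,T)$ be the largest interval on which
the solution exists and satisfies
$$
\mathcal N_p(t)\leq\varepsilon^{1/2}e^{-\gamma t}.
$$
For $\varepsilon_0$ small, $T>0$ and $\mathcal N_p\leq\delta$ on $[0,T)$. In what
follows the constants are independent of $T$ and $\varepsilon$. By (\ref{top}),
$\mathcal N_S(t)\lesssim\varepsilon e^{C_*t}$. Given $T_1<T$, put
$$
M=\sup_{0\leq t\leq T_1}e^{\gamma_1t}\mathcal N_0(t)<\infty .
$$
Interpolation and (\ref{theta}) give, on $[0,T_1]$,
\begin{equation}\label{interp}
\mathcal N_p(t)\lesssim\left(Me^{-\gamma_1t}\right)^{1-\theta}
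\left(\varepsilon e^{C_*t}\right)^\theta
\leq M^{1-\theta}\varepsilon^\theta e^{-\gamma t}.
\end{equation}
Hence the right side of (\ref{src}) is
$\lesssim M^{1-\theta}\varepsilon^\theta e^{-2\gamma t}$, and $2\gamma>\gamma_1$.
We apply Theorem \ref{linear} at each $\omega$, using (\ref{pt}) at $t=0$, and
integrate over $S^2$. This gives
$$
M\lesssim\varepsilon+M^{1-\theta}\varepsilon^\theta ,
$$
and therefore $M\lesssim\varepsilon$. By (\ref{interp}),
$\mathcal N_p(t)\lesssim\varepsilon e^{-\gamma t}$ on $[0,T)$. For
$\varepsilon_0$ small this improves the defining bound of $T$, so $T=\infty$ by
Proposition \ref{cauchy}. Now (\ref{decay}) follows from (\ref{pt}).

We turn to the causal curves. Since $h$ is small, a future directed causal curve
$\Upsilon(\lambda)$ satisfies $|\dot\Upsilon|\leq2\dot t$. The metric
$d\Omega^2+n$ is complete, so $t\to\infty$ along every future inextendible causal
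curve, and the slices $\{t\}\times\Sigma$ are Cauchy hypersurfaces.

Let $\Upsilon$ be an affinely parametrized causal geodesic starting on
$\{t=0\}$, and put
$$
\mathsf E=-g(\dot\Upsilon,\partial_t)=(1+O(\varepsilon))\rho^2\dot t .
$$
The tensor $\Lie_{\partial_t}g_0$ is non-negative for $t\geq0$, and
$|\Lie_{\partial_t}h|\lesssim|h|+|\partial_th|$. Thus
$$
\frac{d\mathsf E}{d\lambda}
=-\frac12(\Lie_{\partial_t}g)(\dot\Upsilon,\dot\Upsilon)
\leq C\varepsilon e^{-\gamma t}\rho^2\dot t^2
\leq2C\varepsilon e^{-\gamma t}\,\mathsf E\,\dot t .
$$
It follows that $\mathsf E$ is bounded, and so is $\dot t$. Since $t\to\infty$,
the geodesic is future complete. If it is timelike with unit speed, then
$1\lesssim\rho^2\dot t^2\lesssim\mathsf E^2\rho^{-2}$, which proves (iii).

Finally, our solution embeds in the maximal development \cite{cbg}. Any point of
that development to the future of $\Sigma$ lies on a timelike geodesic issued
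from $\Sigma$. By completeness this geodesic stays in the image of our solution,
so the image is the whole future of $\Sigma$. For the past we apply the same
argument to $(\bar g,-\bar k)$. This proves (i) and (ii).
\fin

The area radius of the spheres of $g_0$ is $\rho\cosh t$. So (\ref{decay}) implies
decay like the power $-\gamma$ of this radius, uniformly from the bubble out to
null and spacelike infinity. By scaling, the theorem holds for every value of the
radius of the circle at infinity. This value is fixed by the data and determines
the limiting bubble.

\section{Initial data}

We show that Theorem \ref{main} applies to a large family of data without
symmetry: there is one in each conformal class close to that of $\bar g_0$.

\begin{Proposition}
Let $S\geq5$. Let $\hat g$ be a metric such that $\rho^{-2}(\hat g-\bar g_0)$
belongs to $H^\infty_\alpha(\Sigma)$ and has a small enough norm $\hat\varepsilon$
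in $H^{S+1}_\alpha$. Then there exists $v\in H^\infty_\alpha(\Sigma)$ such that
$((1+v)^2\hat g,0)$ are vacuum data with $\varepsilon_S\lesssim\hat\varepsilon$.
\end{Proposition}

{\it Proof.} The constraints reduce to
$\rho^2(-6\Delta_{\hat g}+\Scal\hat g)v=-\rho^2\Scal\hat g$. Since
$\Scal\bar g_0=0$, the right side is $O(\hat\varepsilon)$ in $H^{S-1}_\alpha$. As
a map from $H^{S+1}_\alpha$ to $H^{S-1}_\alpha$, the operator on the left is an
$O(\hat\varepsilon)$ perturbation of $6\mathcal P$, where
$\mathcal P=-\Delta_{S^2}-\Delta-2\nabla_{\nabla w}$. By (\ref{divw}) and
(\ref{hardy}),
$$
(\mathcal Pv,v)_{H^0_\alpha}=\|Dv\|_0^2
-(2\alpha-1)\int(\rho^{-2}+\alpha s^2)v^2\rho^{2\alpha+1}d\Omega\,dn
\geq\alpha(1-\alpha)\|v\|_0^2 .
$$
Hence $\mathcal P$ is coercive on $H^1_\alpha$, and it is invertible by Lemma
\ref{sob}(ii). So is its perturbation, and elliptic regularity gives
$v\in H^\infty_\alpha$.
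\fin

The Brill-Horowitz bubbles \cite{bh,cj} with a circle of radius $1$ at infinity
are the time-symmetric solutions of the constraints
$$
\bar g=\frac{dr^2}{\mathsf U}+\mathsf U\,d\psi^2+r^2d\Omega^2,\qquad
\mathsf U=\frac{(r-r_+)(r-r_++2r_+^2)}{r^2},\qquad r\geq r_+>0 .
$$
Their mass is a positive multiple of $r_+(1-r_+)$, and $r_+=1$ gives $\bar g_0$.

\begin{Corollary}
If $|r_+-1|$ is small enough, the development of the Brill-Horowitz bubble is
causally geodesically complete and converges to the Witten metric, whatever the
sign of its mass.
\end{Corollary}

{\it Proof.} With $r=\rho+r_+-1$ we have
$$
\rho^{-2}(\bar g-\bar g_0)=\Big(\frac{s^2}{\mathsf U}-1\Big)dx^2
+\Big(\frac{\mathsf U}{s^2}-1\Big)b^2d\psi^2
+\Big(\frac{r^2}{\rho^2}-1\Big)d\Omega^2,
$$
and $\mathsf U/s^2=\rho^2(\rho-1+2r_+^2)/\big((\rho+1)r^2\big)$. The three
coefficients are smooth functions of $\rho\geq1$, and the first two vanish at
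$\rho=1$. They are $O(|r_+-1|\rho^{-1})$, together with all their derivatives in
$\rho\partial_\rho$. Since $\alpha<1$, we get
$\varepsilon_S\lesssim|r_+-1|$, and Theorem \ref{main} applies.
\fin

\section{Conclusion and open issues}

We have shown that the Witten bubble attracts all nearby vacuum space-times with
the same circle at infinity. The gravitational Kaluza-Klein modes remain
confined near the bubble, like the scalar modes of \cite{bachelot}. They have a
mass gap, so the de Sitter expansion damps them, and this damping survives the
nonlinear interaction.

Several questions remain. We have not computed the number $S$ of derivatives,
which the interpolation makes large. In the norm (\ref{norm}) a derivative along
the circle gains a factor $\rho^{-1}$ like any other, so the part of the data that
depends on $\psi$ has to decay at a high polynomial rate. It would be interesting
to relax this. For rapidly decaying data one may also look for a radiation field
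and a nonlinear scattering theory, which our estimates do not provide. Finally,
our result is perturbative. The simulations of \cite{sl} suggest that the
Brill-Horowitz bubbles of large negative mass are also complete, and this is
still open.

\section*{Appendix}

We prove Lemma \ref{eqs} and the radial identities of section 5. We write
$\mathsf w$ for the gradient of $w$ with respect to $c$. All traces and
divergences on $N$ refer to $c$ unless stated otherwise. The background satisfies
$$
\nabla^cdw=\rho^{-4}c-dw\otimes dw,\qquad |dw|_c^2=\rho^{-2}-\rho^{-4},\qquad
L=-\rho^2(\Delta_c+3\mathsf w)\ \text{ on functions}.
$$

{\it Tensor and vector parts.} Write $g_\infty=g_3+R^2|dy|^2$, with
$g_3=\rho^2(-dt^2+n)$ and $R=\rho e^t$. The tensor part changes the shape of the
$y$-plane. The vector part replaces $dy^I$ by $dy^I+e^{-t}A^I$, where
$A^I=A_0^Idt+A^I_N$. At first order, the Kaluza-Klein reduction formulas are
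$$
f^\circ=-\tfrac12\rho^2\square_{g_\infty}h^\circ,\qquad
f(\partial_{y^I},\cdot)=-\tfrac12R^{-2}\dv_{g_3}\left(R^4\,d(e^{-t}A^I)\right),
$$
where the divergence acts on the first index. Now
$\rho^2\square_{g_\infty}=-(\partial_t^2+2\partial_t+L)$ on functions of
$(t,x,\psi)$, and $d(e^{-t}A)=e^{-t}(dt\wedge E+dA_N)$. This gives (\ref{tens})
and (\ref{vect}).

{\it Scalar part.} The perturbed metric has lapse $\Lambda=\rho(1+a)$, shift
$\beta$, and spatial metric $q+r^2e^{2t}|dy|^2$ with $q=c+F$, $r=\rho(1+u)$. To
first order, its second fundamental form $\mathsf k$ equals $\kappa/\rho$ along
$N$. Along the $y$-plane it has the double eigenvalue $(1+\kappa_0)/\rho$, where
$\kappa_0=\partial_tu-a-\beta(w)$. Note that $\Theta=u+\kappa_0+\tr\kappa$.

The scalar curvature of the slices is $\mathcal Y-2r^{-2}$, with variation
$Y+4\rho^{-2}u$. The variation of $(\tr\mathsf k)^2-|\mathsf k|^2$ is
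$4\rho^{-2}(\kappa_0+\tr\kappa)$. So the Gauss equation is (\ref{ham}). The
variation of $\rho(\dv\mathsf k-d\tr\mathsf k)$, computed on the slice, is
$$
\dv\kappa-d\tr\kappa+\kappa(\mathsf w,\cdot)+(\tr\kappa)dw-2d(u+\kappa_0)
=\mathcal D\kappa-2d\Theta .
$$
So the Codazzi equation is (\ref{mom}). Along $N$, the evolution equation for
$\mathsf k$ reads to first order
$$
\Ric=K_qq-2r^{-1}\nabla^qdr-\Lambda^{-1}\nabla^qd\Lambda
+\Lambda^{-1}\partial_t\mathsf k+(\tr\mathsf k)\mathsf k ,
$$
which gives (\ref{evol}).

For (\ref{Y}), write $\mathcal Y=2K_q-4\Delta_q\ln r-6|d\ln r|_q^2+2r^{-2}$. The
variations of $2K_q$, $\Delta_q\ln r$ and $|d\ln r|^2_q$ are respectively
\begin{gather*}
\dv\dv F-\Delta_c\tau-3\rho^{-4}\tau,\qquad
\Delta_cu-\langle F,\nabla^cdw\rangle_c-(\dv F-\tfrac12d\tau)(\mathsf w),\\
2\mathsf w(u)-F(\mathsf w,\mathsf w).
\end{gather*}
Hence
$$
Y=\dv\dv F-\Delta_c\tau+4\dv F(\mathsf w)-2\mathsf w(\tau)
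+2F(\mathsf w,\mathsf w)+\rho^{-4}\tau+4\rho^{-2}(L-1)u .
$$
On the other hand $\mathcal DF=\dv F+d\tau+F(\mathsf w,\cdot)+\tau\,dw$, so
$$
\rho^{-3}\dv(\rho^3\mathcal DF)=\dv\dv F+\Delta_c\tau+4\dv F(\mathsf w)
+4\mathsf w(\tau)+2F(\mathsf w,\mathsf w)+(\rho^{-4}+2\rho^{-2})\tau .
$$
The difference of these two expressions is $4\rho^{-2}(L-1)(u+\tau/2)$.

{\it Radial identities.} We use $s'=s\nu=\rho^{-2}$ and
$\nu'=-\nu^2-2\rho^{-2}$. If $\rho^{-2}F$ is radial with components
$F_{11},F_{12},F_{22}$, then
$$
\mathcal DF=\left[(\partial_x+s)(2F_{11}+F_{22})+\nu(F_{11}-F_{22})\right]dx
+\left[F_{12}'+(2\nu+s)F_{12}\right]b\,d\psi .
$$
For $\Lie_\beta c$ the components are $2(\partial_x+s)\beta^1$, $b\vartheta'$ and
$2\nu\beta^1$. Moreover $\rho^{-1}\dv(\rho\beta)=(\partial_x+\nu+2s)\beta^1$.
This gives (\ref{radD}).

For $q=d\ell^2+s^2(1+2\sigma)d\psi^2$ with $d\ell=\rho\,dx$, the variation of
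$\rho^2K_q$ is $-\sigma''-(2\nu-s)\sigma'$. The eigenvalues of
$\rho\,\nabla^qd\rho$ vary by $0$ and $s\sigma'$. With (\ref{evol}) this gives
(\ref{f12}).

Finally put $\mathsf p=\rho^3s$ and $\varphi=(\mathsf p\sigma)'$. By (\ref{f12}),
$$
(\mathsf pf_{22})'-\rho f_{11}=(\partial_t^2+2\partial_t)\varphi
-\left[\mathsf p\left(\sigma''+2(\nu+s)\sigma'\right)\right]'
+\rho\sigma''+\rho(2\nu-s)\sigma' .
$$
The terms without time derivative add up to
$-\varphi''+(\nu+4s)\varphi'-3s^2\varphi$. Indeed, in both expressions the
coefficients of $\sigma''',\sigma'',\sigma',\sigma$ are
$$
-\mathsf p,\qquad -(2\nu+5s)\mathsf p,\qquad
\frac2{\sinh x}-7\sinh x-6\sinh^3x,\qquad 0 .
$$
The substitution $\varphi=\frac12v\sinh^2x$ then gives (\ref{master}).

\section*{Index of Notation}
$$
\begin{array}{llcll}
\rho,w,s,b,\nu,n,c & (\ref{not}) &\quad& L,Z & (\ref{L})\\
a,\beta,F,u,A,h^\circ & (\ref{comp}) && W & (\ref{W})\\
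\mathcal K & (\ref{gauge}) && \varepsilon_S,\mathcal N_j & (\ref{eps})\\
H^k_\alpha,\ \|\cdot\|_k & (\ref{norm}) && \mathcal D,\kappa,\Theta & (\ref{defs})\\
\Pi & (\ref{Pi}) && \mathcal R,P,Y,\mathcal M & \text{section 4}
\end{array}
$$

\begin{thebibliography}{99}

\bibitem{afhs} O. Aharony, M. Fabinger, G. T. Horowitz, E. Silverstein, Clean
time-dependent string backgrounds from bubble baths, {\it JHEP} 07 (2002), 007.

\bibitem{bachelot} A. Bachelot, Waves in the Witten bubble of nothing and the
Hawking wormhole, arXiv:1601.03682.

\bibitem{bh} D. Brill, G. T. Horowitz, Negative energy in string theory,
{\it Phys. Lett. B} 262 (1991), 437--443.

\bibitem{cb} Y. Choquet-Bruhat, {\it General Relativity and the Einstein
Equations}, Oxford University Press, 2009.

\bibitem{cbg} Y. Choquet-Bruhat, R. Geroch, Global aspects of the Cauchy problem
in general relativity, {\it Comm. Math. Phys.} 14 (1969), 329--335.

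\bibitem{cj} S. Corley, T. Jacobson, Collapse of Kaluza-Klein bubbles,
arXiv:gr-qc/9403017.

\bibitem{douglas} M. R. Douglas, Effective potential and warp factor dependency
in string compactifications, {\it JHEP} 03 (2010), 071.

\bibitem{fang} A. J. Fang, Nonlinear stability of the slowly-rotating Kerr-de
Sitter family, arXiv:2112.07183.

\bibitem{gmst} J. Garriga, X. Montes, M. Sasaki, T. Tanaka, Canonical
quantization of cosmological perturbations in the one-bubble open universe,
{\it Nucl. Phys. B} 513 (1998), 343--374.

\bibitem{gautam} O. Gautam, Semilinear wave equations on the Witten bubble
spacetime, arXiv:2609.06609.

\bibitem{hv18} P. Hintz, A. Vasy, The global non-linear stability of the Kerr-de
Sitter family of black holes, {\it Acta Math.} 220 (2018), 1--206.

\bibitem{hv24} P. Hintz, A. Vasy, Stability of the expanding region of Kerr-de
Sitter spacetimes and smoothness at the conformal boundary, arXiv:2409.15460.

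\bibitem{hsw} C. Huneau, A. Stingo, Z. Wyatt, The global stability of the
Kaluza-Klein spacetime, arXiv:2307.15267.

\bibitem{ki} H. Kodama, A. Ishibashi, A master equation for gravitational
perturbations of maximally symmetric black holes in higher dimensions,
{\it Prog. Theor. Phys.} 110 (2003), 701--722.

\bibitem{ringstrom} H. Ringstr\"om, Future stability of the Einstein-non-linear
scalar field system, {\it Invent. Math.} 173 (2008), 123--208.

\bibitem{sl} O. Sarbach, L. Lehner, No naked singularities in homogeneous,
spherically symmetric bubble spacetimes?, arXiv:hep-th/0308116.

\bibitem{ss} H. Shinkai, T. Shiromizu, Fate of Kaluza-Klein bubble,
arXiv:hep-th/0003066.

\bibitem{witten} E. Witten, Instability of the Kaluza-Klein vacuum,
{\it Nucl. Phys. B} 195 (1982), 481--492.

\end{thebibliography}

\end{document}
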